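\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\BA}{{\mathbb A}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\BC}{{\mathbb C}}
\newcommand{\BF}{{\mathbb F}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\BQ}{{\mathbb Q}}
\newcommand{\BR}{{\mathbb R}}
\newcommand{\BV}{{\mathbb V}}
\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\CB}{{\mathcal B}}
\newcommand{\CE}{{\mathcal E}}
\newcommand{\CF}{{\mathcal F}}
\newcommand{\CG}{{\mathcal G}}
\newcommand{\CH}{{\mathcal H}}
\newcommand{\CK}{{\mathcal K}}
\newcommand{\CL}{{\mathcal L}}
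\newcommand{\CN}{{\mathcal N}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\Fn}{{\mathfrak n}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SU}{SU}

\title[Basic locus and complex hyperbolic lattices]{The basic locus of the unitary Shimura variety, and the first cohomology of complex hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a cocompact arithmetic lattice in $\SU(1,n-1)$ with $n\geq 5$. We show that its principal congruence subgroups satisfy $\dim H^1(\Gamma(\Fn),M)=o([\Gamma:\Gamma(\Fn)])\cdot\dim M$, uniformly for all finite dimensional representations $M$ of $\Gamma(\Fn)$ over all fields. In particular, the finite solvable quotients of $\Gamma(\Fn)$ are generated by a number of elements that is sublinear in the index. Bounds of this kind were known in higher rank. We obtain them in real rank one from the basic locus of the Shimura variety at an inert prime, whose Bruhat-Tits building has higher rank.
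\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper gives an application of the geometry of basic loci to the fundamental groups of unitary Shimura varieties. For signature $(1,n-1)$ and an inert prime, the basic locus is a union of Deligne-Lusztig varieties that are indexed by the vertices of a Bruhat-Tits building. This was proved by Vollaard and Wedhorn for hyperspecial level (\cite{Vol}, \cite{VW}) and by Cho for maximal parahoric level (\cite{Cho}). These descriptions have mainly been used to study algebraic cycles. Here we use another feature of them: the real group $\SU(1,n-1)$ has rank one, but the building has dimension
\begin{equation*}
d:=\lfloor (n-1)/2\rfloor .
\end{equation*}
We will show that, when $d\geq 2$, the lattices in $\SU(1,n-1)$ inherit a property of higher rank lattices. Throughout the paper we assume that $n\geq 5$, so that $d\geq 2$.

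We begin with the local statement on which everything rests.

\subsection{The local result: continuation along the building}
Let $\CN$ be the reduced subscheme of the basic Rapoport-Zink space of signature $(1,n-1)$ with hyperspecial level at an odd inert prime $p$, and let $\CB$ be its building. Each vertex $\Lambda$ of $\CB$ gives a smooth projective variety $\CN_\Lambda\subset \CN$ of dimension $d(\Lambda)\leq d$. The strata of dimension one are Fermat curves, so the strata are far from simply connected.

Fix a vertex $x$ with $d(x)=0$ and an \'etale sheaf $\CF$ on $\CN$. We try to continue a section of $\CF$ at the point $\CN_x$ over larger and larger balls of $\CB$. We do this for a class of sheaves that we call Lefschetz sheaves (Definition \ref{def:lef}). It contains the finite \'etale covers. More importantly, it contains the sheaves $R^0\Psi$ of nearby cycles of all $\BF_\ell$-local systems ($\ell\neq p$) on the generic fiber of a Shimura variety uniformized by $\CN$, however wildly they ramify along the special fiber.

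\begin{theorem}[Lemma \ref{lem:count}, Proposition \ref{prop:cont}]\label{thm:local}
For a Lefschetz sheaf, the only obstructions to the continuation lie on an explicit set of Fermat curves, which depends only on $x$. The proportion of these curves among the strata at distance less than $R$ from $x$ decreases exponentially with $R$.
\end{theorem}

\subsection{The global result: cohomology of congruence subgroups}\label{sub:global}
Let $F$ be a CM field with maximal totally real subfield $F^+$. Let $D$ be a central simple $F$-algebra of degree $n$ with an involution $\dagger$ that induces complex conjugation on $F$, and let $H=\Res_{F^+/\BQ}\SU(D,\dagger)$. We assume that $H$ is anisotropic and that $H(\BR)$ is the product of $\SU(1,n-1)$ and a compact group. Fix an $O_{F^+}$-order $\CO$ in $D$. For a nonzero ideal $\Fn$ of $O_{F^+}$, we set
\begin{equation*}
\Gamma:=H(\BQ)\cap\CO,\qquad \Gamma(\Fn):=\lbrace\gamma\in\Gamma \mid \gamma\equiv 1 \bmod \Fn\CO\rbrace .
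\end{equation*}
Every cocompact arithmetic lattice in $\SU(1,n-1)$ is commensurable, up to conjugation, with such a group $\Gamma$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $0<\alpha<(d-1)/2$. There is a constant $C$, depending only on $\Gamma$ and $\alpha$, with the following property. For every proper nonzero ideal $\Fn$, every field, and every finite dimensional representation $M$ of $\Gamma(\Fn)$ over this field,
\begin{equation*}
\dim H^1(\Gamma(\Fn),M)\leq C\,\frac{[\Gamma:\Gamma(\Fn)]}{(\log \Nm\Fn)^{\alpha}}\,\dim M .
\end{equation*}
\end{theorem}

The representation $M$ need not extend to $\Gamma$, and it need not be unitary, semisimple, or of congruence origin. Write $\epsilon(\Fn):=C(\log\Nm\Fn)^{-\alpha}$. The uniformity in $M$ has the following consequences.

\begin{corollary}\label{cor:main}
Let $\Gamma'$ be any subgroup of finite index in $\Gamma(\Fn)$, congruence or not, and let $m=[\Gamma:\Gamma']$.
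\begin{enumerate}
\item Every finite solvable quotient of $\Gamma'$ is generated by at most $\epsilon(\Fn)m+2$ elements.
\item The first Betti number of $\Gamma'$ over any field is at most $\epsilon(\Fn)m$.
\item For every smooth linear algebraic group $L$ over any field, the scheme $\Hom(\Gamma',L)$ has dimension at most $(\epsilon(\Fn)m+1)\dim L$.
\end{enumerate}
\end{corollary}

The method also treats nonsolvable quotients of order prime to $p$. In Section \ref{sub:models} we define a set of primes of positive density, which we call admissible.

\begin{theorem}\label{thm:gen}
Let $p$ be admissible and let $0<\alpha<(d-1)/2$. There is a constant $C_p$ such that, for every proper nonzero ideal $\Fn$ prime to $p$, every finite quotient of $\Gamma(\Fn)$ of order prime to $p$ is generated by at most $C_p[\Gamma:\Gamma(\Fn)](\log\Nm\Fn)^{-\alpha}$ elements.
\end{theorem}

\subsection{Earlier work}
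For lattices of higher rank, the number of generators is sublinear in the covolume, and this bounds $H^1$ uniformly in the coefficients. This was conjectured, and proved for subgroups of right angled lattices, by Ab\'ert, Gelander and Nikolov (\cite{AGN}). It was proved for torsion-free lattices in higher rank simple Lie groups by Fraczyk, Mellick and Wilkens (\cite{FMW}). Their method was extended in \cite{Mel}, \cite{BB}, \cite{Sl1}, \cite{Sl2}. The random covering in Section \ref{sub:cover} belongs to this circle of ideas. In particular, the use of balls whose doubles are small should be credited to \cite{BB} and \cite{Sl1}. These arguments do not apply to the complex ball itself.

In rank one, harmonic analysis gives sublinear bounds for unitary coefficients (see \cite{DW}), and power savings for trivial complex coefficients (see \cite{SX}, \cite{MS}). It does not control other coefficients. For $\BF_p$-coefficients in $p$-adic towers, there is the theory of completed cohomology (see \cite{CE}). A statement that is uniform in the coefficients, as ours is, appears in \cite[Appendix A]{Sin}. It concerns virtually RFRS groups, and the limit there is taken over all finite covers or along towers of solvable covers.

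\begin{remark}
We do not bound the number of generators of $\Gamma(\Fn)$ itself or of its full profinite completion, and we prove nothing in higher degrees. The cases $n=3,4$, where $\CB$ is a tree, remain open. For $n=2$, the bound $o([\Gamma:\Gamma(\Fn)])$ is false.
\end{remark}

The paper is organized as follows. In Section \ref{sec:RZ}, we recall the Bruhat-Tits stratification and find in each stratum a union of smaller strata with affine complement. In Section \ref{sec:cont}, we prove the continuation theorem and cover quotients of $\CB$ by balls with few overlaps. In Section \ref{sec:nearby}, we show that nearby cycles have the required Lefschetz properties, and we bound their cohomology independently of their ramification. In Section \ref{sec:unif}, we recall the uniformization theorem. In Section \ref{sec:proofs}, we prove the global results.

\section{The Rapoport-Zink space $\CN$ and its building}\label{sec:RZ}
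In this section, $p$ is an odd prime, $E=\BQ_{p^2}$, $k=\overline{\BF}_p$, and $W=W(k)$.

\subsection{The Bruhat-Tits stratification}
Consider the moduli space of principally polarized $p$-divisible groups with an $O_E$-action of signature $(1,n-1)$ and a quasi-isogeny of height $0$ to a supersingular framing object. In the notation of \cite{Cho}, it is $\CN^0_{E/\BQ_p}(1,n-1)$. We write $\CN$ for its reduced subscheme over $k$.

The framing object determines a hermitian $E$-vector space $\BV$ of dimension $n$ and Witt index $d$. A \textit{vertex lattice} is an $O_E$-lattice $\Lambda\subset\BV$ with $p\Lambda^\vee\subset\Lambda\subset\Lambda^\vee$. The hermitian $\BF_{p^2}$-vector space $V_\Lambda:=\Lambda/p\Lambda^\vee$ has odd dimension, which we write as $2d(\Lambda)+1$. We extend its form to $V_{\Lambda,k}$, linearly in the first variable and Frobenius-linearly in the second. Let $\tau$ be the Frobenius of $V_{\Lambda,k}$ over $\BF_{p^2}$. For a subspace $U$, we put $U^\perp=\lbrace v\mid (v,U)=0\rbrace$. Then $(U^\perp)^\perp=\tau U$.

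\begin{theorem}[\cite{Vol}, \cite{VW}; see also \cite{Cho}]\label{thm:VW}
The scheme $\CN$ is connected. It is a locally finite union of closed subvarieties $\CN_\Lambda$, indexed by the vertex lattices, with the following properties.
\begin{enumerate}
\item $\CN_\Lambda\cap\CN_{\Lambda'}=\CN_{\Lambda\cap\Lambda'}$ if $\Lambda\cap\Lambda'$ is a vertex lattice. Otherwise the intersection is empty.
\item $\CN_\Lambda$ is smooth, projective and connected of dimension $d(\Lambda)$. It is the variety of subspaces $U\subset V_{\Lambda,k}$ of dimension $d(\Lambda)+1$ with $U^\perp\subset U$.
\item The vertex lattices $\Lambda'\subset\Lambda$ correspond to the totally isotropic subspaces $L\subset V_\Lambda$, by $\Lambda'/p\Lambda^\vee=L^\perp$. We have $d(\Lambda')=d(\Lambda)-\dim L$ and $\CN_{\Lambda'}=\lbrace U\mid L\subset U^\perp\rbrace$.
\item If $d(\Lambda)=0$, then $\CN_\Lambda$ is a point, whose Dieudonn\'e module is the direct sum of $\Lambda\otimes_{O_E}W$ and its dual. If $d(\Lambda)=1$, then $\CN_\Lambda$ is the Fermat curve of degree $p+1$.
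\end{enumerate}
\end{theorem}

We write $S$ for the set of vertex lattices with $d(\Lambda)=0$.

\subsection{A divisor in $\CN_\Lambda$}
Let $d(\Lambda)\geq1$, and let $\Lambda_0\in S$ be contained in $\Lambda$. We define
\begin{equation*}
Z(\Lambda,\Lambda_0):=\bigcup_{\Lambda_0\subset\Lambda'\subset\Lambda,\ d(\Lambda')=d(\Lambda)-1}\CN_{\Lambda'} .
\end{equation*}

\begin{lemma}\label{lem:affine}
The variety $\CN_\Lambda\setminus Z(\Lambda,\Lambda_0)$ is affine.
\end{lemma}
\begin{proof}
Let $L\subset V_{\Lambda,k}$ be the $\tau$-stable isotropic subspace of dimension $d(\Lambda)$ that corresponds to $\Lambda_0$. The subspaces complementary to $L$ form an affine open subset of the Grassmannian. So it suffices to show that a point $U\in\CN_\Lambda(k)$ lies in $Z(\Lambda,\Lambda_0)$ if and only if $U\cap L\neq0$.

Put $A:=U^\perp\cap L^\perp=(U+L)^\perp$. Then $\dim A=\dim (U\cap L)$. The vectors of $A$ are isotropic, and the form on the line $L^\perp/L$ is nonzero. Hence $A\subset L$. Since $A\subset U^\perp\subset U$, we get $A=U\cap L$. Moreover $U^\perp\subset(U^\perp)^\perp=\tau U$, and so $A\subset\tau U\cap L=\tau A$. Thus $A$ is defined over $\BF_{p^2}$. If $U\cap L\neq0$, it follows that $U^\perp$ contains a rational line of $L$, which means that $U\in Z(\Lambda,\Lambda_0)$. The converse holds because $U^\perp\subset U$.
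\end{proof}

\subsection{Coordinates on the building}
The chains of vertex lattices are the simplices of the Bruhat-Tits building $\CB$ of $\SU(\BV)$ (\cite[Theorem 3.6]{Vol}). For $z\in\CB$, let $\Lambda(z)$ be the smallest lattice among the vertices of the open simplex that contains $z$. Then
\begin{equation}\label{eq:semi}
\Lambda(z')\subset\Lambda(z)\quad\text{for all $z'$ near $z$.}
\end{equation}

A Witt decomposition $\BV=\BV_0\oplus\bigoplus_{i=1}^d(Ee_i\oplus Ef_i)$ gives an apartment $\BR^d$, on which
\begin{equation}\label{eq:coord}
\Lambda(z)=\Lambda_{an}\oplus\bigoplus_{i=1}^d\left(p^{\lceil z_i\rceil}O_Ee_i\oplus p^{\lceil -z_i\rceil}O_Ef_i\right).
\end{equation}
Here $\Lambda_{an}$ is the maximal integral lattice of the anisotropic space $\BV_0$. The vertices are the points of $(\frac12\BZ)^d$, and $d(\Lambda(z))$ is the number of integral coordinates of $z$. In particular, $S$ meets the apartment in $(\frac12+\BZ)^d$. The Euclidean metrics on the apartments make $\CB$ a proper CAT(0) space. We write $B(x,R)$ for the open ball. Balls are convex, so the intersection of two balls is connected or empty.

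\begin{definition}
Let $x\in S$. A vertex $\Lambda$ is \textit{critical} for $x$ if $d(\Lambda)=1$ and, in some apartment, $\Lambda$ and $x$ differ in exactly one coordinate. For a ball $B=B(x,R)$, we write $\Cr(B)$ for the set consisting of $x$ and the vertices in $B$ that are critical for $x$.
\end{definition}

Let $v(R):=\vert S\cap B(x,R)\vert$, which does not depend on $x\in S$. Let $w(R)$ be the maximum, over all vertices $\Lambda$, of the number of $x\in S$ with $\Lambda\in\Cr(B(x,R))$. Define $a\in\BR^d$ by $a_i=2(n+1-2i)$. We have $a_1>\dots>a_d>0$, and $a_1<\vert a\vert$ because $d\geq2$.

\begin{lemma}\label{lem:count}
For $R\geq1$, we have
\begin{equation*}
v(R)\asymp R^{(d-1)/2}p^{\vert a\vert R},\qquad \vert\Cr(B(x,R))\vert\ll p^{a_1R},\qquad w(R)\ll p^{a_1R}.
\end{equation*}
\end{lemma}
\begin{proof}
The vertices in $S$ are special. The relative position of two of them is a vector $\lambda\in\BZ^d$ with $\lambda_1\geq\dots\geq\lambda_d\geq0$, and their distance is $\vert\lambda\vert$. The vector $a$ is the sum of the positive roots, counted with multiplicity. By the formula for the size of a Cartan double coset (\cite{Mac}), the number of vertices in position $\lambda$ from $x$ is $\asymp p^{\langle a,\lambda\rangle}$.

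For $s\geq1$, the cap $\lbrace\vert\lambda\vert<R,\ \langle a,\lambda\rangle\geq\vert a\vert(R-s)\rbrace$ lies in a cylinder of height $s$ and radius $\sqrt{2Rs}$. So it has $O(s^dR^{(d-1)/2})$ lattice points. Summing over $s$ gives the upper bound for $v(R)$. For $s=3\sqrt d$ and large $R$, the cap consists of dominant vectors and contains a cylinder of height $2\sqrt d$ and radius $\sqrt R$. This gives the lower bound.

If $\Lambda$ is critical for $x$ and $\dist(x,\Lambda)<R$, then $\Lambda$ is adjacent to a vertex of $S$ that is in position $(j,0,\dots,0)$ from $x$, with $j<R$. Relative position is symmetric, and vertices have bounded valency. This proves the other two bounds.
\end{proof}

\section{Continuation of sections}\label{sec:cont}

\subsection{Lefschetz sheaves}
For an \'etale sheaf of sets $\CF$ on $\CN$, we write $\CF(\Lambda):=H^0(\CN_\Lambda,\CF)$.

\begin{definition}\label{def:lef}
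We call $\CF$ a \textit{Lefschetz sheaf} if it satisfies the following conditions.
\begin{enumerate}
\item[(L1)] For $\Lambda'\subset\Lambda$, the restriction $\CF(\Lambda)\to\CF(\Lambda')$ is injective.
\item[(L2)] If $d(\Lambda)\geq2$, then every section of $\CF$ over a divisor $Z(\Lambda,\Lambda_0)$ extends to $\CN_\Lambda$.
\end{enumerate}
\end{definition}

Let $\CF$ be such a sheaf. We regard the maps in (L1) as inclusions. For $d(\Lambda)\geq2$, we have
\begin{equation}\label{eq:L2}
\CF(\Lambda)=\bigcap_{\Lambda_0\subset\Lambda'\subset\Lambda,\ d(\Lambda')=d(\Lambda)-1}\CF(\Lambda')\qquad\text{in }\CF(\Lambda_0).
\end{equation}
Indeed, sections over these $\CN_{\Lambda'}$ that agree at the point $\CN_{\Lambda_0}$ agree on the pairwise intersections by (L1). So they glue to a section over $Z(\Lambda,\Lambda_0)$, and (L2) applies.

We now transfer $\CF$ to the building. For a subset $\Omega\subset\CB$, let $\CF(\Omega)$ be the set of families $(s_z)_{z\in\Omega}$, with $s_z\in\CF(\Lambda(z))$, such that $s_z$ restricts to $s_{z'}$ for all $z'\in\Omega$ near $z$. By \eqref{eq:semi}, these are the sections over $\Omega$ of a sheaf on $\CB$ whose stalk at $z$ is $\CF(\Lambda(z))$. We will use two properties of it.

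\begin{itemize}
\item If $\Omega$ is connected, two elements of $\CF(\Omega)$ that agree at one point are equal. The locus where they agree is open by definition and closed by (L1).
\item We have $\CF(\CB)=H^0(\CN,\CF)$. If $\Lambda'\subsetneq\Lambda$, then $\Lambda(z)=\Lambda'$ on the half-open edge $[\Lambda',\Lambda)$. So an element of $\CF(\CB)$ is a compatible system of sections over the $\CN_\Lambda$, and these glue by Theorem \ref{thm:VW}(1).
\end{itemize}

\subsection{The continuation theorem}
Fix $x\in S$. For each critical vertex $\Lambda$, choose a point $z_\Lambda$ of the open segment $(x,\Lambda)$ so close to $\Lambda$ that $\Lambda(z)$ is constant on $[z_\Lambda,\Lambda)$. Then $\Lambda(z_\Lambda)$ lies in $S$ and is contained in $\Lambda$.

\begin{proposition}\label{prop:cont}
Let $\CF$ be a Lefschetz sheaf, let $r>0$, and let $s\in\CF(B(x,r))$. Assume that
\begin{equation}\label{eq:test}
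s_{z_\Lambda}\in\CF(\Lambda)
\end{equation}
for every critical vertex $\Lambda$ with $\dist(x,\Lambda)=r$. Then $s$ extends to $B(x,r')$ for some $r'>r$.
\end{proposition}
\begin{proof}
Let $z$ be a point at distance $r$ from $x$. Choose a small ball $B_z$ around $z$ on which \eqref{eq:semi} holds, and let $A:=B_z\cap B(x,r)$. This set is convex and nonempty. We claim that $s_{z'}\in\CF(\Lambda(z))$ for some $z'\in A$. We choose an apartment containing $x$ and $z$, and distinguish three cases.

\textbf{Case 1}. Some coordinate $z_i$ is neither an integer nor equal to $x_i$. Moving this coordinate slightly towards $x_i$, we get a point $z'\in A$. By \eqref{eq:coord}, $\Lambda(z')=\Lambda(z)$, and the claim holds.

In the other cases, each $z_i$ is an integer or equals $x_i$. So $z$ is a vertex $\Lambda$, and it differs from $x$ in exactly $d(\Lambda)\geq1$ coordinates.

\textbf{Case 2}. $d(\Lambda)=1$. Then $\Lambda$ is critical. Since $s$ is constant on $[z_\Lambda,\Lambda)$, the claim follows from \eqref{eq:test}.

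\textbf{Case 3}. $t:=d(\Lambda)\geq2$. Let $z'\in A$ be a point of the segment $[x,z)$, so close to $z$ that $z$ is a vertex of the open simplex $\sigma$ containing $z'$. No coordinate of $z'$ is an integer, so $\Lambda_0:=\Lambda(z')$ lies in $S$. By \eqref{eq:L2}, it suffices to show that $s_{z'}\in\CF(\Lambda')$ whenever $\Lambda_0\subset\Lambda'\subset\Lambda$ and $d(\Lambda')=t-1$.

Take a second apartment that contains $\sigma$ and the simplex $\lbrace\Lambda_0,\Lambda',\Lambda\rbrace$. We can choose its coordinates so that
\begin{equation*}
z=(\underbrace{0,\dots,0}_{t},\tfrac12,\dots,\tfrac12),\qquad \Lambda'=z+(\tfrac12,0,\dots,0),\qquad \Lambda_0=(\tfrac12,\dots,\tfrac12).
\end{equation*}
Since $\Lambda(z')=\Lambda_0$, we have $z'\in(0,1)^d$. For small $\eta>0$, the point $z'':=z+(\eta,0,\dots,0)$ is therefore closer to $z'$ than $z$ is. Hence
\begin{equation*}
\dist(x,z'')\leq\dist(x,z')+\dist(z',z'')<\dist(x,z),
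\end{equation*}
and $z''\in A$. We have $\Lambda(z'')=\Lambda'$, and the lattice is $\Lambda_0$ along $(z'',z']$. Thus $s_{z'}$ is the restriction of $s_{z''}\in\CF(\Lambda')$. This proves the claim.

By the claim and the connectedness of $A$, there is a unique $s_z\in\CF(\Lambda(z))$ that induces $s$ on $A$. By uniqueness, these elements extend $s$ to a section over the closed ball. A section over a closed subset of a metric space extends to a neighborhood (\cite[II.3.3.1]{God}). Since the closed ball is compact, this neighborhood contains a larger ball.
\end{proof}

For small $r$ we have $\CF(B(x,r))=\CF(x)$, and a ball contains only finitely many critical vertices. So we obtain the following.

\begin{corollary}\label{cor:cont}
An element $s\in\CF(x)$ extends to $B(x,R)$ if it satisfies \eqref{eq:test} at each critical vertex in $B(x,R)$, where these conditions are imposed in order of increasing distance from $x$. If $\CF$ is a sheaf of vector spaces, the codimension of $\CF(B(x,R))$ in $\CF(x)$ is at most
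\begin{equation*}
\sum_{\Lambda\in B(x,R)\text{ critical}}\dim \CF(\Lambda(z_\Lambda))/\CF(\Lambda).
\end{equation*}
\end{corollary}

\subsection{Coverings by balls}\label{sub:cover}
Fix $0<\alpha<(d-1)/2$. The implied constants in this subsection depend only on $p$, $n$ and $\alpha$.

\begin{lemma}\label{lem:cover}
Let $R$ be sufficiently large. Let $\Delta\subset U(\BV)$ be a subgroup that acts freely and cocompactly on $\CB$, with $\dist(x,\gamma x)\geq3R$ for all $x\in S$ and $\gamma\neq1$. Let $c$ be a positive $\Delta$-invariant function on the vertices, and let $\Vert c\Vert$ be its sum over a set of representatives of the orbits. Then there are finitely many balls $B_i$, with centers in $S$, such that:
\begin{enumerate}
\item the $\Delta$-translates of the $B_i$ cover $\CB$;
\item the number of triples $(i,j,\gamma)$ with $B_i\cap\gamma B_j\neq\emptyset$ is $O(R^{-\alpha}\vert\Delta\backslash S\vert)$;
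\item $\sum_i\sum_{\Lambda\in\Cr(B_i)}c(\Lambda)=O(R^{-\alpha}\Vert c\Vert)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $m=\vert\Delta\backslash S\vert$, $R_0=\sqrt d$, and $u=d\log R/v(R)$. Mark each $\Delta$-orbit in $S$ independently with probability $u$. Call $x\in S$ \textit{missed} if $B(x,R)$ contains no marked vertex. The vertices of $S$ in this ball lie in distinct orbits, so $x$ is missed with probability $(1-u)^{v(R)}\leq R^{-d}$.

We take a large ball $B(x,R+R_0)$ for one $x$ in each marked orbit, and a small ball $B(x,R_0)$ for one $x$ in each missed orbit. Every point of $\CB$ is at distance less than $R_0$ from $S$, so (1) holds.

We estimate the expected number of triples in (2) with Lemma \ref{lem:count}. Distinct vertices of $S$ at distance less than $2R+2R_0$ lie in distinct orbits. So the triples with two large balls contribute at most
\begin{equation*}
m\left(u+u^2v(2R+2R_0)\right)\ll m(\log R)^2R^{-(d-1)/2}.
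\end{equation*}
The events that $x$ is missed and that $x'$ is marked are either incompatible or independent. So the triples with a small ball contribute at most
\begin{equation*}
mR^{-d}\left(2uv(R+2R_0)+v(2R_0)\right)\ll mR^{-d}\log R .
\end{equation*}
Since $\Delta$ acts freely, we can count the orbits of pairs $(x,\Lambda)$ by fixing $\Lambda$. So the expected value of the sum in (3) is at most
\begin{equation*}
\left(u\,w(R+R_0)+R^{-d}w(R_0)\right)\Vert c\Vert\ll R^{-d}\Vert c\Vert,
\end{equation*}
where we used $a_1<\vert a\vert$. By Markov's inequality, with positive probability both quantities are at most three times these bounds.
\end{proof}

\section{Nearby cycles of local systems}\label{sec:nearby}
Let $K$ be an algebraic closure of $W[1/p]$, and let $O_K$ be the integral closure of $W$ in $K$. In this section, $X$ is a smooth projective $W$-scheme of relative dimension $g$, and $\ell\neq p$ is a prime. Let $\CG$ be an $\BF_\ell$-local system on $X_K$. We make no assumption on its ramification along $X_k$.

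Let $j:X_K\to X_{O_K}$ and $i:X_k\to X_{O_K}$ be the inclusions. We write $R\Psi\CG=i^*Rj_*\CG$ and $\Psi\CG=i^*j_*\CG$. Recall that $R\Psi$ preserves constructibility, commutes with smooth pullback and proper pushforward, and is exact for the perverse $t$-structure (\cite[4.4]{BBD}, \cite[Section 4]{Ill}).

\subsection{Lefschetz properties}

\begin{lemma}\label{lem:lef}
Let $Y\subset X_k$ be a closed subset.
\begin{enumerate}
\item If $Y$ is connected, then $H^0(Y,\Psi\CG)$ injects into the stalk at any point of $Y$. In particular, its dimension is at most $\rank\CG$.
\item Let $Z\subset Y$ be closed. Assume that $Y\setminus Z$ has a stratification by smooth affine varieties, each of pure dimension at least $2$. Then $H^0(Y,\Psi\CG)\to H^0(Z,\Psi\CG)$ is bijective.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The strict local rings of $X_{O_K}$ are domains, so their generic fibers are nonempty and connected. The stalks of $j_*\CG$ are the sections of $\CG$ over these generic fibers. Hence they have dimension at most $\rank\CG$, and the specialization maps between them are injective. The zero locus of a section over $Y$ is therefore open and stable under specialization. So it is empty or all of $Y$.

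(2) Let $T$ be a stratum, of dimension $e\geq2$. The complex $R\Psi\CG[g]$ is perverse, and $T$ is locally defined in $X_k$ by $g-e$ equations. Restriction to the zero locus of one function has perverse amplitude $[-1,0]$. So $R\Psi\CG\vert_T$ lies in perverse degrees $\geq e$. Since $T$ is affine, Artin's theorem (\cite[4.1]{BBD}) gives $H^b_c(T,R\Psi\CG)=0$ for $b<e$. Thus $H^b_c(Y\setminus Z,R\Psi\CG)=0$ for $b\leq1$, which proves the assertion.
\end{proof}

\subsection{A uniform bound}
The proof of the next proposition measures a complex by its restrictions to generic linear sections. This idea comes from quantitative sheaf theory (\cite{SFFK}). We give a direct argument, which works with $\BF_\ell$-coefficients.

\begin{proposition}\label{prop:bound}
Let $Y\subset X_k$ be a closed subset. There is a constant $C(X,Y)$, independent of $\ell$ and $\CG$, such that
\begin{equation*}
\sum_b\dim H^b(Y,R\Psi\CG)\leq C(X,Y)\rank\CG .
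\end{equation*}
\end{proposition}
\begin{proof}
We write $\CK=R\Psi\CG$, and $\vert\cdot\vert$ for the total dimension of the cohomology of a complex of vector spaces. Choose an embedding $X\subset\BP^N_W$ for which $Y$ is the intersection of $X_k$ with finitely many hyperplanes. For a closed subset $Z\subset X_k$, let $Z_j$ be its intersection with $j$ independent generic hyperplanes, over an algebraically closed extension of $k$. Put $b_j(Z):=\vert R\Gamma(Z_j,\CK)\vert$. This vanishes for $j>g$.

\textbf{Step 1}. We show that $b_j(X_k)\leq C\rank\CG$. Let $P$ be the $j$-th power of the dual projective space over $O_K$, and let $I\subset X\times P$ be the incidence scheme. The projection $q:I\to X$ is smooth and $\pi:I\to P$ is proper. Hence $b_j(X_k)$ is the total dimension of the stalk of $R\Psi(R\pi_*q^*\CG)$ at the generic point of $P_k$. The strict local ring of $P$ at this point is a valuation ring with value group $\BQ$. So the absolute Galois group of its fraction field is a pro-$p$ group. As $\ell\neq p$, the stalk is the space of invariants of this group in the cohomology of $\CG$ on the geometric generic fiber of $\pi$. This fiber is a fixed variety in characteristic $0$, and we can regard it as a complex variety. The number of simplices in a triangulation of it is a suitable $C$.

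\textbf{Step 2}. Let $\CL$ be a bounded constructible complex on $\BP^1$ over an algebraically closed field, with geometric generic stalk $\CL_\eta$. We show that, for every closed point $t$,
\begin{equation}\label{eq:line}
\vert\CL_t\vert\leq\vert R\Gamma(\BP^1,\CL)\vert+2\vert\CL_\eta\vert .
\end{equation}
Let $\CH^b$ be the cohomology sheaves of $\CL$, with generic ranks $r_b$. The kernel of $\CH^b_t\to\CH^b_\eta$ consists of sections supported at $t$. So $\dim\CH^b_t\leq r_b+\dim H^0(\BP^1,\CH^b)$. In the hypercohomology spectral sequence, the only differential at $H^0(\BP^1,\CH^b)$ has target $H^2(\BP^1,\CH^{b-1})$, which has dimension at most $r_{b-1}$. So $\dim H^0(\BP^1,\CH^b)\leq\dim H^b(\BP^1,\CL)+r_{b-1}$. Summing over $b$ gives \eqref{eq:line}.

\textbf{Step 3}. Let $Z\subset X_k$ be closed, and let $Z'$ be its intersection with an arbitrary hyperplane. Consider the pencil spanned by this hyperplane and a further generic one. Let $\tilde Z_j\subset Z_j\times\BP^1$ be the total space of the pencil on $Z_j$. The map $\tilde Z_j\to Z_j$ is a $\BP^1$-bundle over the base locus $Z'_{j+1}$ and an isomorphism elsewhere. Thus $\vert R\Gamma(\tilde Z_j,\CK)\vert\leq b_j(Z)+b_{j+1}(Z')$. We apply \eqref{eq:line} to the pushforward of $\CK$ from $\tilde Z_j$ to $\BP^1$, and we get
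\begin{equation*}
b_j(Z')\leq b_j(Z)+b_{j+1}(Z')+2b_{j+1}(Z).
\end{equation*}
By descending induction on $j$, we have $\max_jb_j(Z')\leq3(g+1)\max_jb_j(Z)$. Starting from Step 1 and cutting by the hyperplanes that define $Y$, we obtain the bound for $b_0(Y)$.
\end{proof}

\section{Uniformization of unitary Shimura varieties}\label{sec:unif}
We return to the notation of Section \ref{sub:global}.

\subsection{Integral models}\label{sub:models}
The pair $(D,\dagger)$ comes from a PEL datum for the algebra $D^{op}$ acting on the vector space $D$ (see \cite[I.7]{HT}). Its group $G$ is the group of unitary similitudes with rational multiplier, and $G^{der}=H$. For a suitable CM type, the signature is $(1,n-1)$ at one place and $(0,n)$ at the others. Let $K(\Fn)\subset G(\BA_f)$ be the group of elements that preserve $\CO\otimes\hat\BZ$ and act trivially on $\CO/\Fn\CO$.

Suppose that $\Fn$ is divisible by an integer $\geq3$. An element of $G(\BQ)\cap K(\Fn)$ has multiplier $1$. Its reduced norm is a root of unity that is congruent to $1$ modulo $\Fn$. Hence $G(\BQ)\cap K(\Fn)=\Gamma(\Fn)$. This group is torsion-free, and $\Gamma(\Fn)\backslash\BB^{n-1}$ is a connected component of the Shimura variety of level $K(\Fn)$. Here $\BB^{n-1}$ is the complex ball.

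\begin{definition}
An odd prime $p$ is \textit{admissible} if it splits completely in $F^+$, all places of $F^+$ over $p$ are inert in $F$, and the PEL datum is unramified at $p$ with self-dual lattice $\CO\otimes\BZ_p$.
\end{definition}

Almost all primes whose Frobenius in the Galois closure of $F$ is complex conjugation are admissible. We fix an admissible $p$ and an isomorphism between $\BC$ and the field $K$ of Section \ref{sec:nearby}. We also fix an ideal $\Fn_0$ that is prime to $p$ and divisible by a sufficiently large integer.

Let $\Fn$ be a multiple of $\Fn_0$ that is prime to $p$. The moduli space of level $K(\Fn)$ in \cite{Kot} is smooth over $W$. It is projective because $H$ is anisotropic (\cite{MP}). Let $X(\Fn)$ be its connected component with $X(\Fn)(\BC)=\Gamma(\Fn)\backslash\BB^{n-1}$. The map $X(\Fn)\to X(\Fn_0)$ is finite \'etale of degree $[\Gamma(\Fn_0):\Gamma(\Fn)]$.

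\subsection{The basic locus}
Let $X(\Fn)^{ss}\subset X(\Fn)_k$ be the basic locus. By Morita equivalence, the universal $p$-divisible group amounts to one unitary $p$-divisible group of signature $(1,n-1)$ and $[F^+:\BQ]-1$ others of signature $(0,n)$. The latter have no moduli. The Ekedahl-Oort strata of $X(\Fn)_k$ are smooth (\cite{ViW}) and affine (\cite{GK}). By the classification in \cite{BW} (see also \cite{VW}), each of them is contained in the basic locus or is disjoint from it, and in the second case it has pure dimension at least $d+1$. Therefore Lemma \ref{lem:lef}(2) gives
\begin{equation}\label{eq:globallef}
H^0(X(\Fn)_K,\CG)=H^0(X(\Fn)_k,\Psi\CG)=H^0(X(\Fn)^{ss},\Psi\CG)
\end{equation}
for every $\BF_\ell$-local system $\CG$ on $X(\Fn)_K$ with $\ell\neq p$. In particular, $X(\Fn)^{ss}$ is nonempty and connected.

The reduced Rapoport-Zink space of our datum is a disjoint union of copies of $\CN$. So the uniformization theorem \cite[Theorem 6.30]{RZ} gives isomorphisms
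\begin{equation*}
\Theta:\Delta(\Fn)\backslash\CN\simeq X(\Fn)^{ss},
\end{equation*}
compatible with change of $\Fn$. Here $\Delta(\Fn)$ is the group of self-quasi-isogenies of a basic abelian variety that respect its additional structures, preserve the chosen copy of $\CN$, and lie in $K(\Fn)$ away from $p$. It acts freely on $\CN$, and
\begin{equation*}
[\Delta(\Fn_0):\Delta(\Fn)]=[\Gamma(\Fn_0):\Gamma(\Fn)].
\end{equation*}
The multiplier of an element of $\Delta(\Fn)$ is positive and is a unit at every prime, so it equals $1$. Thus $\Delta(\Fn)\subset U(\BV)$. The action on $\CB$ is cocompact, because $X(\Fn)^{ss}$ has finitely many irreducible components.

\begin{lemma}\label{lem:inj}
There are constants $c_1,c_2>0$, independent of $\Fn$ and $\Fn_0$, such that
\begin{equation*}
\dist(x,\gamma x)\geq c_1\log\Nm\Fn-c_2
\end{equation*}
for all $x\in S$ and all $\gamma\neq1$ in $\Delta(\Fn)$.
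\end{lemma}
\begin{proof}
Let $A$ be the abelian variety at the point $\Theta(\CN_x)$. We regard $\gamma$ as a quasi-isogeny of $A$. Its Rosati adjoint is $\gamma^{-1}$. Let $e=\lfloor\dist(x,\gamma x)\rfloor$. By \eqref{eq:coord} and Theorem \ref{thm:VW}(4), $p^e\gamma$ and $p^e\gamma^{-1}$ are endomorphisms of $A[p^\infty]$. On the prime-to-$p$ Tate module, $\gamma^{\pm1}\equiv1$ modulo $\Fn$. Therefore, for every nonzero $b\in\Fn^{-1}$, the elements
\begin{equation*}
\phi=bp^e(\gamma-1),\qquad\phi'=bp^e(\gamma^{-1}-1)
\end{equation*}
are nonzero endomorphisms of $A$, and they are adjoint to each other. So $\Tr(\phi\phi')$ is a positive integer. The eigenvalues of $\gamma$ have absolute value $1$, and hence
\begin{equation*}
1\leq\Tr(\phi\phi')\leq8\dim A\cdot p^{2e}\max_{\iota:F^+\to\BR}\vert\iota(b)\vert^2 .
\end{equation*}
By Minkowski's theorem, we can choose $b$ with $\max_\iota\vert\iota(b)\vert\ll(\Nm\Fn)^{-1/[F^+:\BQ]}$. The lemma follows.
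\end{proof}

By this lemma, we can and do choose $\Fn_0$ so that every $\gamma\neq1$ in $\Delta(\Fn_0)$ moves every point of $\CB$ by more than $\sqrt d$. Then each $\CN_\Lambda$ is disjoint from its translates. So $\Theta$ embeds it as a smooth closed subvariety of $X(\Fn)_k$. Lemma \ref{lem:affine} and Lemma \ref{lem:lef} now give the following.

\begin{proposition}\label{prop:islef}
For every $\BF_\ell$-local system $\CG$ on $X(\Fn)_K$ with $\ell\neq p$, the $\Delta(\Fn)$-equivariant sheaf $\Theta^*\Psi\CG$ on $\CN$ is a Lefschetz sheaf.
\end{proposition}

\section{Cohomology and generators of congruence subgroups}\label{sec:proofs}
We fix $0<\alpha<(d-1)/2$.

\subsection{The bound at one prime}
We keep the notation of Section \ref{sec:unif}. In this subsection, the implied constants may depend on $\Gamma$, $\alpha$, $p$ and $\Fn_0$, but not on $\Fn$, $\ell$ or $M$.

\begin{proposition}\label{prop:oneprime}
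Let $\Fn$ be a multiple of $\Fn_0$ that is prime to $p$, and let $m=[\Gamma(\Fn_0):\Gamma(\Fn)]$. Let $M$ be a representation of $\Gamma(\Fn)$ over $\BF_\ell$ of dimension $r\geq1$, with $\ell\neq p$. Then
\begin{equation*}
\dim H^1(\Gamma(\Fn),M)\ll mr(\log\Nm\Fn)^{-\alpha}.
\end{equation*}
\end{proposition}
\begin{proof}
Since $\Gamma(\Fn)$ is finitely generated, we may assume that $\Nm\Fn$ is large. Write $X=X(\Fn)$ and $\Delta=\Delta(\Fn)$. We regard $M$ as a local system on $X_K$. Put $V:=H^1(X_K,M)=H^1(\Gamma(\Fn),M)$ and $h:=\dim V$. Let
\begin{equation*}
0\to M\to\CE\to V\to0
\end{equation*}
be the extension of the constant sheaf $V$ whose connecting map $V\to H^1(X_K,M)$ is the identity. Then $H^0(X_K,\CE)=H^0(X_K,M)$. Let $\CF:=\Theta^*\Psi\CE$. By \eqref{eq:globallef}, we have
\begin{equation}\label{eq:few}
\dim\CF(\CB)^\Delta=\dim H^0(X^{ss},\Psi\CE)\leq r .
\end{equation}
We will bound $h$ by constructing many elements of $\CF(\CB)^\Delta$.

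\textbf{Step 1}. Since $X$ is smooth, $R\Psi V=V$. So for each vertex $\Lambda$ there is an exact sequence
\begin{equation}\label{eq:exact}
0\to H^0(\CN_\Lambda,\Psi M)\to\CF(\Lambda)\to V\to H^1(\CN_\Lambda,R\Psi M).
\end{equation}
The first term has dimension at most $r$ by Lemma \ref{lem:lef}(1). Define
\begin{equation*}
c(\Lambda):=r+\dim H^1(\CN_\Lambda,R\Psi M).
\end{equation*}
By \eqref{eq:exact}, the image of $\CF(\Lambda)$ in $V$ has codimension at most $c(\Lambda)$. Also, for $\Lambda'\subset\Lambda$ we have $\dim\CF(\Lambda')\leq h+r$, and so $\dim\CF(\Lambda')/\CF(\Lambda)\leq c(\Lambda)$.

A single value $c(\Lambda)$ may be much larger than $r$, but we can bound the average. Let $f:X\to X(\Fn_0)$ be the covering map, and let $Y$ be the image of $\CN_\Lambda$ in $X(\Fn_0)_k$. There are finitely many such $Y$. The preimage $f^{-1}(Y)$ is the disjoint union of the $\CN_{\gamma\Lambda}$ for $\gamma\in\Delta\backslash\Delta(\Fn_0)$. Hence
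\begin{equation*}
\bigoplus_{\gamma\in\Delta\backslash\Delta(\Fn_0)}H^1(\CN_{\gamma\Lambda},R\Psi M)=H^1(Y,R\Psi f_*M).
\end{equation*}
The local system $f_*M$ has rank $mr$ and lives on the fixed variety $X(\Fn_0)_K$. So Proposition \ref{prop:bound} gives $\Vert c\Vert\ll mr$.

\textbf{Step 2}. By Lemma \ref{lem:inj}, we can apply Lemma \ref{lem:cover} to $\Delta$ and $c$ with $R\asymp\log\Nm\Fn$. Let $B_i$ be the resulting balls, and let $T\geq1$ be the number of triples in Lemma \ref{lem:cover}(2). Put $\kappa_i:=\sum_{\Lambda\in\Cr(B_i)}c(\Lambda)$. Since $\vert\Delta\backslash S\vert\ll m$, we have
\begin{equation*}
T\ll mR^{-\alpha},\qquad\sum_i\kappa_i\ll mrR^{-\alpha}.
\end{equation*}
Each $B_i$ is connected, so there is a map $\CF(B_i)\to V$. By Proposition \ref{prop:islef}, Corollary \ref{cor:cont} and Step 1, its image has codimension at most $\kappa_i$. Let $P\subset\bigoplus_i\CF(B_i)$ be the space of tuples $(s_i)$ whose entries all have the same image in $V$. It surjects onto the intersection of these images, and so
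\begin{equation*}
\dim P\geq h-\sum_i\kappa_i .
\end{equation*}

\textbf{Step 3}. For each triple $(i,j,\gamma)$, choose a point $z\in B_i\cap\gamma B_j$. For $(s_i)\in P$, the difference $(s_i)_z-(\gamma s_j)_z$ maps to $0$ in $V$. By \eqref{eq:exact}, it lies in a space of dimension at most $r$. If it vanishes, then $s_i=\gamma s_j$ on the connected set $B_i\cap\gamma B_j$. Therefore, on a subspace of $P$ of codimension at most $rT$, the translates of the $s_i$ glue to an element of $\CF(\CB)^\Delta$. This subspace injects into $\CF(\CB)^\Delta$. By \eqref{eq:few}, we conclude that
\begin{equation*}
h\leq r+rT+\sum_i\kappa_i\ll mrR^{-\alpha}.\qedhere
\end{equation*}
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We will use two elementary facts. Let $\Gamma_2\subset\Gamma_1$ be a subgroup of finite index $e$. For a representation $M$ of $\Gamma_2$, Shapiro's lemma gives
\begin{equation}\label{eq:shapiro}
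H^1(\Gamma_2,M)=H^1(\Gamma_1,\operatorname{Ind}M),\qquad\dim\operatorname{Ind}M=e\dim M .
\end{equation}
For a representation $M$ of $\Gamma_1$, a cocycle is determined by its restriction to $\Gamma_2$ and its values on coset representatives. So
\begin{equation}\label{eq:up}
\dim H^1(\Gamma_1,M)\leq\dim H^1(\Gamma_2,M)+(e+1)\dim M .
\end{equation}

First we reduce to prime fields. The group $\Gamma(\Fn)$ is finitely presented. So $M$ is defined over a finitely generated domain, and $\dim H^1$ is computed from the ranks of two matrices over it. We invert suitable nonzero minors and reduce modulo a maximal ideal. This gives a representation over a finite field with the same dimension and the same $\dim H^1$. Restriction of scalars does not change their ratio. So we may assume that $M$ is a representation over some $\BF_\ell$.

Next, fix an admissible prime $p$, and let $\Fn$ be a proper ideal prime to $p$. The index $[\Gamma(\Fn):\Gamma(\Fn_0\Fn)]$ is at most $\vert\CO/\Fn_0\CO\vert$. By strong approximation, $[\Gamma:\Gamma(\Fn)]$ grows at least like a power of $\Nm\Fn$. Hence Proposition \ref{prop:oneprime} for $\Fn_0\Fn$, together with \eqref{eq:up}, proves the theorem for all $\Fn$ prime to $p$ and all $\ell\neq p$, with a constant that depends on $p$.

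Finally, fix three admissible primes $p_1,p_2,p_3$, and let $\Fn$ and $\ell$ be arbitrary. Let $\Fn_i$ be the prime-to-$p_i$ part of $\Fn$. For $i\neq j$, the ideal $\Fn$ divides $\Fn_i\Fn_j$. So $\Nm\Fn_i\geq(\Nm\Fn)^{1/2}$ for at least two values of $i$. For one of them, $p_i\neq\ell$. We apply \eqref{eq:shapiro} to $\Gamma(\Fn)\subset\Gamma(\Fn_i)$ and use the previous paragraph. This proves the theorem.\qed

\subsection{Proof of Corollary \ref{cor:main}}
Put $\beta=\epsilon(\Fn)m$. By Theorem \ref{thm:main} and \eqref{eq:shapiro}, we have $\dim H^1(\Gamma',M)\leq\beta\dim M$ for every $M$. This gives (2). The space of cocycles has dimension at most $(\beta+1)\dim M$. The tangent spaces of $\Hom(\Gamma',L)$ at geometric points are spaces of cocycles with values in the Lie algebra of $L$, and (3) follows.

For (1), let $e=\lfloor\beta\rfloor+2$, and let $Q\neq1$ be a finite solvable quotient of $\Gamma'$. Let $A$ be a minimal normal subgroup of $Q$. It is elementary abelian. By induction on $\vert Q\vert$, we can choose $e$ generators of $Q/A$. They have $\vert A\vert^e$ systems of lifts to $Q$. Each system generates either $Q$ or a complement of $A$, and each complement arises from exactly one system. The number of complements is at most
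\begin{equation*}
\vert Z^1(Q/A,A)\vert\leq\vert Z^1(\Gamma',A)\vert\leq\vert A\vert^{\beta+1}<\vert A\vert^e .
\end{equation*}
So some system generates $Q$.\qed

\subsection{Proof of Theorem \ref{thm:gen}}
The index $[\Gamma(\Fn):\Gamma(\Fn_0\Fn)]$ is bounded, so we may assume that $\Fn_0$ divides $\Fn$ and that $\Nm\Fn$ is large. Write $X=X(\Fn)$, $\Delta=\Delta(\Fn)$, and $m=[\Gamma(\Fn_0):\Gamma(\Fn)]$. By the specialization theorem (\cite[Exp.~X]{SGA1}), every finite quotient of $\Gamma(\Fn)$ of order prime to $p$ is a quotient of $\Pi:=\pi_1(X_k,y)$, where $y$ is a base point. We will show that $\Pi$ is topologically generated by $O(m(\log\Nm\Fn)^{-\alpha})$ elements.

Let $X'\to X_k$ be a finite \'etale cover, and let $\CF$ be the sheaf of sections of its pullback to $\CN$. The cover lifts to $X$. We apply Lemma \ref{lem:lef}(2) to the permutation local system of the lift. For $d(\Lambda)\geq2$, it shows that the restrictions of $X'$ to $\CN_\Lambda$ and to $Z(\Lambda,\Lambda_0)$ have the same connected components. Hence $\CF$ is a Lefschetz sheaf. In the same way, \eqref{eq:globallef} shows that every section of $X'$ over $X^{ss}$ extends to $X_k$.

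We apply Lemma \ref{lem:cover} with $c=1$ and $R\asymp\log\Nm\Fn$, and obtain balls $B_i$ with centers $x_i$. We make the following choices, all independent of $X'$. For each $i$, we choose an \'etale path from $y$ to $\Theta(\CN_{x_i})$. Along a segment $[x_i,z]$, the lattice $\Lambda(\cdot)$ takes finitely many values, and consecutive values are nested. We concatenate paths inside the corresponding strata to get an \'etale path from $\CN_{x_i}$ to any given point of $\CN_{\Lambda(z)}$. Every element of $\CF([x_i,z])$ is parallel along this path.

Now let $\xi$ be a point of the fiber $X'_y$, and transport it to $\CF(x_i)$. The fundamental group of the Fermat curve is topologically generated by $p(p-1)$ elements. So each condition \eqref{eq:test} in Corollary \ref{cor:cont} says that $\xi$ is fixed by $p(p-1)$ specified elements of $\Pi$. If all these conditions hold, we obtain sections $s_i\in\CF(B_i)$. For a triple $(i,j,\gamma)$, the equality $s_i=\gamma s_j$ on $B_i\cap\gamma B_j$ can be tested at one point. So it says that $\xi$ is fixed by one more specified element of $\Pi$.

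Let $\Sigma\subset\Pi$ be the set of all these elements. It does not depend on $X'$, and $\vert\Sigma\vert\ll mR^{-\alpha}$ by Lemma \ref{lem:cover}. If $\xi$ is fixed by $\Sigma$, then the $s_i$ glue to a section of $X'$ over $X^{ss}$. This section extends to $X_k$, and so $\xi$ is fixed by $\Pi$. Taking $X'$ to be the cover attached to an open subgroup that contains $\Sigma$, we see that this subgroup is $\Pi$. Hence $\Sigma$ generates $\Pi$ topologically.\qed

\end{document}
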